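\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theol}{Theorem}
\renewcommand{\thetheol}{\Alph{theol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\al}{\alpha}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\varep}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\bF}{\mathbf F}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Kazhdan groups of circle diffeomorphisms]{Thompson related groups and the critical regularity of Kazhdan groups on the circle}
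\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Navas states that a group of $C^{3/2}$ diffeomorphisms of the circle with Kazhdan's property (T) is finite.
We prove that the exponent $3/2$ is optimal: for every $r<3/2$ there is an infinite simple Kazhdan group of $C^r$ diffeomorphisms of the circle.
In particular, the theorem does not extend to class $C^1$.

Our groups are generated by Thompson's group $T$ and one further diffeomorphism.
The latter is built from the cloning map $g\mapsto(g,g)$, which in Jones' technology gives rise to discrete loop groups.
More generally, for $p\geq 2$ and $r<1+1/p$ we place any finitely generated group of smooth orientation-preserving circle diffeomorphisms inside a finitely generated simple group of $C^r$ diffeomorphisms having the fixed point property on $L^p$.
\end{abstract}
\maketitle

\section*{Introduction}

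Jones' technology turns functors on the category of binary forests into actions of Thompson's groups $F\subset T\subset V$ \cite{Jones17}.
One of its main uses has been to decide whether a Thompson related group has Kazhdan's property (T) or, at the other extreme, the Haagerup property \cite{BJ19,Bro19}.
This problem is also among the motivations for Brothier's study of the fraction groups attached to a group and two of its endomorphisms \cite{Bro20a,Bro20b}.

For $T$ itself the problem is a special case of a central question of one-dimensional dynamics: how regularly can a Kazhdan group act on the circle $S^1$?
We answer this question in the present article, using groups that contain $T$.
All groups are given the discrete topology.
For $0<\al<1$ we write $\Diff_+^{1+\al}(S^1)$ for the group of orientation-preserving $C^1$ diffeomorphisms whose derivative is $\al$-H\"older.

\subsection*{Kazhdan groups and the circle}
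We recall what is known.

$\bullet$ Navas, building on work of Reznikov \cite{Rez00}, proved that a Kazhdan subgroup of $\Diff^r_+(S^1)$ is finite when $r>3/2$ \cite{Nav02}.
The same holds for $r=3/2$, see \cite{BFGM07,Nav11} and \cite[Section 1]{Nav18}.
Since Ghys and Sergiescu made $T$ act smoothly \cite{GS87}, it follows that $T$ is not a Kazhdan group.

$\bullet$ For specific classes of groups less regularity is needed.
Lattices in simple Lie groups of higher rank act through finite groups already in class $C^1$ \cite{Ghys99,BM99}.
Kazhdan groups of piecewise smooth homeomorphisms are finite as well \cite{Cor21,LMT20}.

$\bullet$ Navas suggested that his theorem should remain true in class $C^1$ \cite{Nav06}.
The range below $3/2$ is left open in his problem list, where Question 2 asks for an infinite Kazhdan group of circle homeomorphisms \cite{Nav18}.
Regularity is a separate issue from that question.
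A countable group of circle homeomorphisms can always be conjugated to a bi-Lipschitz one \cite{DKN07}, whereas class $C^1$ imposes algebraic restrictions \cite{Thu74b}.
For instance, $\mathrm{SL}_2(\Z)\ltimes\Z^2$, the basic source of relative property (T), acts faithfully on the circle by homeomorphisms but not by $C^1$ diffeomorphisms, see \cite[Section 1]{Nav18}.

\subsection*{Construction of groups}
Consider the monoidal functor that sends the tree with two leaves to the cloning map $g\mapsto(g,g)$.
In the associated fraction group an element $g$ is identified with the product of its clones over the leaves of any tree \cite{Bro20b}.
Now let $g$ be a homeomorphism of the interval, and let its clones act on the dyadic intervals attached to the leaves.
The product of the clones, which we call a \textit{diagonal} of $g$, is no longer equal to $g$.
We ask instead that it be a short word in the generators.

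In $F$, a diagonal with $N$ clones has length of order $N$.
We adjoin one element $y$ which brings this length down to about $N^\al$ for one large value of $N$, and does so for the diagonal of $y$ too.
Two exponents then compete.
The element $y$ has class $C^{1+\al}$, while Pythagoras' theorem forces property (T) as soon as $N^\al$ is much smaller than $N^{1/2}$.

\subsection*{Presentation of the main results}

\begin{theol}\label{theol:A}
Let $r\geq 1$ be a real number.
The group $\Diff_+^r(S^1)$ contains an infinite Kazhdan group if and only if $r<3/2$.
\end{theol}

The necessity is the theorem of Navas.
The sufficiency is the case $p=2$ of the following result.

\begin{theol}[Theorem \ref{theo:main}]\label{theol:B}
Let $2\leq p<\infty$ and $0<\al<1/p$, and let $H$ be a finitely generated subgroup of $\Diff_+^\infty(S^1)$.
There is a group $G$ with $H\subset G\subset\Diff_+^{1+\al}(S^1)$ such that:
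\begin{enumerate}
\item $G$ is generated by a copy of $T$ and one more element;
\item $G$ is simple;
\item every affine isometric action of $G$ on a Hilbert space or on an $L^p$-space has a fixed point.
\end{enumerate}
In particular, $G$ is an infinite Kazhdan group.
\end{theol}

Lifting to the universal cover gives nontrivial Kazhdan groups of $C^r$ diffeomorphisms of the line for all $r<3/2$, see Corollary \ref{cor:line}.
By Thurston's stability theorem $\Diff_+^1([0,1])$ contains no such group \cite{Thu74b}.

{\bf Comparison with other Thompson related Kazhdan groups.}
Sauer and Schesler recently proved that the Brin--Thompson group $nV$ has property (T) for large $n$ \cite{SS26}.
Their criterion uses permutations of many coordinates, and relations that make a product of two copies of a generator conjugate to one of them.
Our criterion, Theorem \ref{theo:criterion}, replaces such relations by an estimate on word lengths.
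This is the flexibility that allows us to control derivatives.

\subsection*{Further comments on the results and proofs}
Consider an affine isometric action of $G$ and a subgroup $\Ga$ made of elements supported in an interval.
The short diagonals allow us to halve the displacement of a point under $\Ga$, at the cost of a short move followed by one of finitely many elements of $T$.
Iterating, we find that the orbits of $\Ga$, and then those of $T$, grow at most logarithmically.
Hence $T$ has almost fixed points that are not far away.
Starting from these points the elements of $T$ cost almost nothing, and a second use of the same step produces almost fixed points for all of $G$.

Several ingredients are classical.
The decomposition of a cocycle on a product of groups in Lemma \ref{lem:halving} is that of Shalom \cite{Sha00}, see also \cite{BFGM07}.
The rescaling argument of Lemma \ref{lem:compact} and the passage from slow growth to almost fixed points can be found in \cite{Sha00,Gro03,CTV07,NS11}, and the martingale inequality we use is Pisier's \cite{Pis75}.
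Storing diffeomorphisms on disjoint intervals and recovering them with commutators is the method by which Calegari--Freedman and Avila produce distorted elements \cite{CF06,Avi08}.
What we add is the criterion itself and a diffeomorphism that stores a root of its own diagonal.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and collect standard facts on Thompson's groups, diffeomorphisms and affine actions.
Our convention for commutators is $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Thompson's groups and clones}\label{sec:thompson}

{\bf Standard dyadic intervals.}
Put $\psi_i(x)=(x+i)/2$ for $i=0,1$ and $x\in[0,1]$.
For a binary word $w=w_1\cdots w_k$ of length $|w|=k$ we set $\psi_w=\psi_{w_1}\circ\cdots\circ\psi_{w_k}$.
We call $I_w=\psi_w([0,1])$ a standard dyadic interval (in short \textit{sdi}).
A set of words is an \textit{antichain} if the corresponding sdi have disjoint interiors.
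A tuple of words is \textit{separated} if the corresponding closed intervals are pairwise disjoint, lie in $(0,1)$, and are listed from left to right.

We identify $S^1$ with $\R/\Z$ and regard increasing homeomorphisms of $[0,1]$ as homeomorphisms of $S^1$.
We call such a homeomorphism \textit{compactly supported} if it is the identity near $0$ and $1$.
By a \textit{dyadic arc} we mean a closed arc of $S^1$ with two distinct dyadic endpoints.

{\bf Clones.}
If $g$ is an increasing homeomorphism of $[0,1]$, its clone $g[w]$ is equal to $\psi_wg\psi_w^{-1}$ on $I_w$ and to the identity elsewhere.
The map $g\mapsto g[w]$ is an injective morphism and $(g[v])[u]=g[uv]$.
Clones on distinct words of an antichain commute.
For $k\geq1$ we obtain a morphism
$$\Delta_k:g\mapsto\prod_{|w|=k}g[w].$$

{\bf Thompson's groups.}
The group $T$ consists of the orientation-preserving homeomorphisms $t$ of $S^1$ for which there is a finite subdivision of $[0,1]$ into sdi $I_u$, on each of which $t$ has the form $\psi_v\psi_u^{-1}$.
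We write $N(t)$ for the smallest number of intervals in such a subdivision.
The stabiliser of $0$ is the group $F$, with its two usual generators $x_0,x_1$.
We use the following facts, see \cite{CFP96} and, for the last assertion of (T3), \cite{BCS01}.

\begin{enumerate}
\item[(T1)] Let $K\subset(0,1)$ be a finite union of sdi.
A strictly increasing map $K\to(0,1)$ that is piecewise of the form $\psi_v\psi_u^{-1}$ extends to an element of $F$.
\item[(T2)] The group $T$ is simple and transitive on dyadic arcs.
It is generated by three elements with slopes in $\{1/2,1,2\}$.
The elements of $T$ supported in $I_w$ form the group $F[w]$.
The compactly supported elements of $F$ form $[F,F]$.
\item[(T3)] We have $N(tt')\leq N(t)+N(t')$ and $N(t^{-1})=N(t)$.
For $f\in F$ we have $N(f)\leq N(f[w])$, and the word length of $f$ is at most a constant times $N(f)$.
\end{enumerate}

Two consequences of (T1) will be used repeatedly.
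First, given separated tuples $(u_1,\dots,u_n)$ and $(v_1,\dots,v_n)$ there is $f\in F$ with $f\psi_{u_i}=\psi_{v_i}$ for all $i$.
This element satisfies $f\,g[u_i]\,f^{-1}=g[v_i]$ for \textit{every} $g$.
Second, a compactly supported $g$ is conjugate under $F$ to each of its clones.

\subsection{Smooth actions}\label{sec:smooth}

We need the smooth action of Ghys and Sergiescu \cite{GS87}, together with a bound on derivatives.
We recall the construction.

\begin{proposition}\label{prop:GS}
Let $\lambda>2$.
After conjugating by an increasing homeomorphism of $[0,1]$, the maps $\psi_0,\psi_1$ are smooth on $[0,1]$ with $\lambda^{-1}\leq\psi_i'\leq1$, and $T\subset\Diff_+^\infty(S^1)$.
\end{proposition}

\begin{proof}
Choose a smooth $1$-periodic function $\chi\leq\lambda-1$ of mean $1$ which vanishes to infinite order on $\Z$ and is positive elsewhere.
Put $\varphi(x)=x+\int_0^x\chi$, so that $\varphi(x+1)=\varphi(x)+2$.
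The maps $x\mapsto\varphi^{-1}(x+i)$, $i=0,1$, have the required derivatives, and their images subdivide $[0,1]$.
They strictly decrease distances.
By compactness, the images of their $k$-fold compositions have lengths tending uniformly to $0$.
They are therefore simultaneously conjugate to $\psi_0,\psi_1$.

In the new coordinate an element $t\in T$ is smooth away from finitely many dyadic points.
Let $x$ be one of them.
For large $n$, the covering of $S^1$ induced by $\varphi^n$ sends both $x$ and $t(x)$ to $0$ and provides smooth charts at these two points.
In these charts $t$ is a power of $\varphi$ on each side of $0$.
All powers of $\varphi$ are infinitely tangent to the identity at $0$, so $t$ is smooth at $x$.
\end{proof}

Let $\Diff_c^\infty$ be the group of compactly supported smooth diffeomorphisms of $[0,1]$.
By the work of Epstein, Herman, Mather and Thurston it is simple \cite{Thu74a,Ban97}.
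In particular it is perfect.
It is also generated by the time-one maps of smooth vector fields with compact support in $(0,1)$, since these generate a normal subgroup.
Finally, $\Diff_+^\infty(S^1)$ is generated by its elements supported in proper arcs \cite{Ban97}.

\subsection{Affine actions}\label{sec:affine}

Fix $2\leq p<\infty$.

{\bf Clarkson spaces.}
We say that a real Banach space $\cB$ is a \textit{Clarkson space} if
$$\Big\|\frac{\xi+\eta}2\Big\|^p+\Big\|\frac{\xi-\eta}2\Big\|^p\leq\frac{\|\xi\|^p+\|\eta\|^p}2\quad\text{for all }\xi,\eta\in\cB.$$
Hilbert spaces and $L^p$-spaces are examples.
The class is closed under ultraproducts and under $\cB\mapsto L^p(\Omega;\cB)$.
Its members are uniformly convex, hence reflexive, and nonempty closed convex subsets admit nearest points.
We only use the inequality through the following immediate consequence:
\begin{equation}\label{eq:UC}
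\|\xi\|\leq\Big\|\frac{\xi+\eta}2\Big\|\quad\Longrightarrow\quad\|\xi-\eta\|^p\leq2^{p-1}\big(\|\eta\|^p-\|\xi\|^p\big).
\end{equation}
The hypothesis holds if $\xi=P\eta$ for a projection $P$ of norm at most one.
It also holds if $\xi$ is the point of least norm in a convex set containing $\eta$.

{\bf Invariant vectors.}
Let $\pi$ be a linear isometric representation of a group $K$ on a reflexive space.
The strong closure of the convex hull of $\pi(K)$ contains an operator $P$ satisfying $P\pi(g)=\pi(g)P=P$ for all $g\in K$.
It is a projection of norm at most one onto the invariant vectors, which we call the \textit{ergodic projection}.
One obtains it by integrating $\pi$ against Ryll-Nardzewski's invariant mean on weakly almost periodic functions \cite[Section 3.1]{Gre69}.
In a Hilbert space it is the orthogonal projection.

{\bf Displacement.}
From now on an \textit{action} is an affine isometric action on a Clarkson space.
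For a finite set $S$ of group elements we put
$$\delta_S(\xi)=\max_{s\in S}\|s\xi-\xi\|.$$
This function is convex and continuous.
A word $g$ of length $n$ in $S\cup S^{-1}$ satisfies $\|g\xi-\xi\|\leq n\,\delta_S(\xi)$.

\begin{lemma}\label{lem:compact}
Let $K$ be a group with a finite generating set $S$.
\begin{enumerate}
\item Let $S_1,\dots,S_N$ be finite subsets of $K$.
Assume that every action of $K$ having a point $\xi$ with $\delta_S(\xi)\leq1$ has a point $\zeta$ with $\min_i\delta_{S_i}(\zeta)<1/2$.
Then there is a constant $C$ such that, for every action and every point $\xi$, some point $\zeta$ satisfies
$$\|\zeta-\xi\|\leq C\,\delta_S(\xi)\quad\text{and}\quad\min_i\delta_{S_i}(\zeta)\leq\delta_S(\xi)/2.$$
\item If $\inf\delta_S=0$ for every action of $K$, then every action of $K$ has a fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (1).
Suppose that the conclusion fails with $C=n$ for an action on $\cB_n$ and a point $\xi_n$, for each $n\geq1$.
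Then $\delta_S(\xi_n)>0$.
After translating and rescaling we have $\xi_n=0$ and $\delta_S(0)=1$, and $\min_i\delta_{S_i}>1/2$ on the ball of radius $n$.
Each element of $K$ moves $0$ by at most its word length, so $K$ acts on an ultraproduct of the $\cB_n$ along a free ultrafilter.
For this action $\delta_S(0)=1$ and $\min_i\delta_{S_i}\geq1/2$ everywhere, a contradiction.

Proof of (2).
Apply (1) repeatedly with $N=1$ and $S_1=S$.
This gives a Cauchy sequence along which $\delta_S$ tends to $0$.
\end{proof}

\section{General properties of groups with short diagonals}\label{sec:criterion}

No differentiability is involved in this section, and we use the standard dyadic coordinate.
Let $y$ be \textit{any} compactly supported homeomorphism of $[0,1]$.
Put
$$\Sigma=\{x_0,x_1,y\},\qquad\La=\langle\Sigma\rangle=\langle F,y\rangle,\qquad G=\langle T,y\rangle.$$
Since $y[w]$ is conjugate to $y$ under $F$, we have $\La[w]\subset\La$ for every word $w$.

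\begin{definition}\label{def:short}
We say that $\La$ has \textit{short diagonals} if there is a nonempty finite antichain $W$ such that each of the three elements
$$d_s=\prod_{w\in W}s[w01],\quad s\in\Sigma,$$
has word length at most $|W|^{1/p}/8$ with respect to $\Sigma$.
\end{definition}

This section is devoted to the following criterion.

\begin{theorem}\label{theo:criterion}
If $y\in[\La,\La]$ and $\La$ has short diagonals, then every action of $G$ on a Clarkson space has a fixed point.
\end{theorem}

We assume these two hypotheses until the end of the section.

\subsection{Halving the displacement}

\begin{lemma}\label{lem:halving}
There is a constant $C_1$ with the following property.
For every action of $\La$ and every point $\xi$ there are $w\in W$ and a point $\zeta$ such that
$$\|\zeta-\xi\|\leq C_1\delta_\Sigma(\xi)\quad\text{and}\quad\delta_{\Sigma[w01]}(\zeta)\leq\delta_\Sigma(\xi)/2.$$
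\end{lemma}

\begin{proof}
By Lemma \ref{lem:compact} we may assume that $\delta_\Sigma(\xi)\leq1$ and look for $w,\zeta$ with $\delta_{\Sigma[w01]}(\zeta)<1/2$.
Let $\pi$ be the linear part of the action and put $b(g)=g\xi-\xi$, so that $b(gh)=b(g)+\pi(g)b(h)$.

The subgroups $\La[w]$, $w\in W$, commute with each other.
Hence their ergodic projections $P_w$ commute with each other and with $\pi(\La[v])$ for all $v\in W$.
Put
$$R_w=\prod_{v\in W\setminus\{w\}}P_v\quad\text{and}\quad Q_w=R_w(1-P_w).$$

{\bf Claim:} We have $R_wb(s[w01])=Q_wb(d_s)$ for all $s\in\Sigma$ and $w\in W$.

Take $v\neq w$ in $W$, $g\in\La[v]$ and $h\in\La[w]$.
The equality $b(gh)=b(hg)$ reads $(\pi(h)-1)b(g)=(\pi(g)-1)b(h)$.
Applying $P_v$ we find that $P_vb(g)$ is $\La[w]$-invariant, and so $Q_wb(g)=0$.
The cocycle identity now gives $Q_wb(d_s)=Q_wb(s[w01])$.

It remains to see that $R_wP_wb$ vanishes at $s[w01]$.
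The restriction of this map to $\La[w]$ is a morphism into an abelian group.
Moreover, $s[01]\in[\La,\La]$.
Indeed, $F[01]\subset[F,F]$, and $y[01]$ is conjugate in $\La$ to $y\in[\La,\La]$.
Therefore $s[w01]$ lies in the derived group of $\La[w]$, which proves the claim.

Enumerate $W=\{w_1,\dots,w_N\}$ and put $E_0=1$ and $E_i=P_{w_1}\cdots P_{w_i}$.
For any vector $\eta$ we have $\|Q_{w_i}\eta\|\leq\|E_{i-1}\eta-E_i\eta\|$.
By \eqref{eq:UC},
$$\sum_{i=1}^N\|Q_{w_i}\eta\|^p\leq2^{p-1}\sum_{i=1}^N\big(\|E_{i-1}\eta\|^p-\|E_i\eta\|^p\big)\leq2^{p-1}\|\eta\|^p.$$
We apply this to $\eta=b(d_s)$, whose norm is at most $N^{1/p}/8$.
Using the claim we obtain
$$\sum_{w\in W}\sum_{s\in\Sigma}\|R_wb(s[w01])\|^p\leq3\cdot2^{p-1}\cdot8^{-p}N<2^{-p}N.$$
Hence there is $w\in W$ with $\|R_wb(h)\|<1/2$ for all $h\in\Sigma[w01]$.

The operator $R_w$ is a strong limit of convex combinations $\sum_jc_j\pi(g_j)$ in which all $g_j$ commute with $\La[w]$.
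For $\zeta=\sum_jc_jg_j\xi$ and $h\in\La[w]$ we have
$$h\zeta-\zeta=\sum_jc_j(g_jh\xi-g_j\xi)=\sum_jc_j\pi(g_j)b(h).$$
A good enough approximation of $R_w$ thus gives $\delta_{\Sigma[w01]}(\zeta)<1/2$.
\end{proof}

\begin{notation}
Fix an action of $G$ on a Clarkson space $\cB$.
Put $J=I_{01}$ and $\Ga=\La[01]$, and equip $\Ga$ with the generating set $\Sigma[01]$.
For $\varep>0$ and $\xi\in\cB$ we set
$$D=\delta_{\Sigma[01]},\qquad Z_\varep=\{\zeta\in\cB:\ D(\zeta)\leq\varep\},\qquad\rho_\xi(\varep)=\dist(\xi,Z_\varep).$$
The sets $Z_\varep$ are closed and convex.
For each $w\in W$ choose $\tau_w\in F$ with $\tau_w\psi_{01}=\psi_{01w01}$, and put $\Theta=\{\tau_w:\ w\in W\}$.
\end{notation}

\begin{lemma}\label{lem:rho}
All the sets $Z_\varep$ are nonempty, and
\begin{equation}\label{eq:rho}
\rho_\xi(\varep/2)\leq\rho_\xi(\varep)+C_1\varep+\delta_\Theta(\xi)\quad\text{for all }\xi\in\cB,\ \varep>0.
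\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\in Z_\varep$.
Apply Lemma \ref{lem:halving} to the point $\eta$ and to the action of $\La$ through the morphism $g\mapsto g[01]$.
We get $w\in W$ and $\zeta$ with $\|\zeta-\eta\|\leq C_1\varep$ and $\delta_{\Sigma[01w01]}(\zeta)\leq\varep/2$.
Since $\Sigma[01w01]=\tau_w\Sigma[01]\tau_w^{-1}$, the point $\tau_w^{-1}\zeta$ belongs to $Z_{\varep/2}$.
Moreover,
$$\|\tau_w^{-1}\zeta-\xi\|=\|\zeta-\tau_w\xi\|\leq C_1\varep+\|\eta-\xi\|+\delta_\Theta(\xi).$$
As $Z_\varep$ is nonempty for large $\varep$, both assertions follow.
\end{proof}

\subsection{Almost fixed points for Thompson's group $T$}

Fix a point $o\in\cB$ and put $\beta(g)=\|go-o\|$.
This function on $G$ is symmetric and subadditive.
Fix also a finite symmetric generating set $\Omega$ of $T$ containing the identity.
In the rest of the section $C$ denotes a constant that may change from line to line and may depend on the action and on $o$.
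Iterating \eqref{eq:rho} gives
\begin{equation}\label{eq:log}
\rho_o(\varep)\leq C\log(2/\varep)\quad\text{for all }0<\varep\leq1.
\end{equation}

\begin{lemma}\label{lem:growth}
We have $\beta(t)\leq C\log n$ whenever $t\in T$ is a product of $n\geq2$ elements of $\Omega$.
\end{lemma}

\begin{proof}
By (T3) it suffices to prove that
\begin{equation}\label{eq:growth}
\beta(t)\leq C\log(1+N(t))\quad\text{for all }t\in T.
\end{equation}
Let $g\in\Ga$ have word length $n\geq1$.
Comparing $o$ with its nearest point in $Z_{1/n}$ we get
$$\beta(g)\leq2\rho_o(1/n)+1\leq C\log(1+n).$$
Together with (T3) this proves \eqref{eq:growth} for $t\in F[01]$.

Call the four sdi $I_w$ with $|w|=2$ the \textit{quarters}, and call a union of three quarters a \textit{large arc}.
There are four large arcs, and each is mapped onto $J$ by an element of $T$.
By conjugation, \eqref{eq:growth} holds for all $t$ supported in a large arc.

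Let $u$ be a word with $|u|\geq2$ and let $\bar u$ be its prefix of length two.
Let $A$ be the large arc made of $I_{\bar u}$ and its two neighbouring quarters.
On each side of $I_u$, the remaining part of $A$ can be subdivided into at least one and at most $|u|$ sdi.
Subdivide the neighbouring quarter on that side into the same number of sdi, and match the two subdivisions.
This defines $a_u\in T$, supported in $A$, with $a_u\psi_u=\psi_{\bar u}$ and $N(a_u)\leq2|u|+2$.

Now consider any $t\in T$.
There are words $u,v$ of lengths between $2$ and $N(t)+2$ with $t\psi_u=\psi_v$.
Let $\theta\in T$ be the rotation sending $I_{\bar v}$ to $I_{\bar u}$; there are four possibilities for it.
The element $t'=\theta a_vta_u^{-1}$ is the identity on $I_{\bar u}$, so it is supported in a large arc.
Moreover, $N(a_u)$, $N(a_v)$ and $N(t')$ are at most $CN(t)$.
Writing $t=a_v^{-1}\theta^{-1}t'a_u$ we obtain \eqref{eq:growth}.
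\end{proof}

\begin{lemma}\label{lem:almostT}
Put $\varep_n=n^{-1/p}\log n$.
For each $n\geq2$ there is a point $\xi_n$ with
$$\|\xi_n-o\|\leq C\log n\quad\text{and}\quad\delta_\Omega(\xi_n)\leq C\varep_n.$$
\end{lemma}

\begin{proof}
Define $o_0=o$ and $o_{j+1}=|\Omega|^{-1}\sum_{t\in\Omega}to_j$.
By Lemma \ref{lem:growth} we have $\|o_j-o\|\leq C\log n$ for $j\leq n$.
Let $t_1,\dots,t_n$ be independent uniform elements of $\Omega$ and put
$$M_i=t_1\cdots t_i\,o_{n-i}-o,\quad0\leq i\leq n.$$
Since the action is affine, $M_i$ is the conditional expectation of $M_{i+1}$ given $t_1,\dots,t_i$.
Applying \eqref{eq:UC} in $L^p(\Omega^n;\cB)$ and summing over $i$ yields
$$\sum_{i=0}^{n-1}\mathbf E\|M_{i+1}-M_i\|^p\leq2^{p-1}\,\mathbf E\|M_n\|^p\leq C(\log n)^p.$$
The left-hand side equals $\sum_{j=0}^{n-1}|\Omega|^{-1}\sum_{t\in\Omega}\|to_j-o_{j+1}\|^p$.
Hence for some $j<n$ we have $\|to_j-o_{j+1}\|\leq C\varep_n$ for all $t\in\Omega$.
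As $\Omega$ contains the identity, we may take $\xi_n=o_j$.
\end{proof}

\subsection{Almost fixed points for the whole group}

\begin{lemma}\label{lem:compress}
The set $T_J=\{t\in T:\ t(J)\subset J\}$ generates $T$, and $t\Ga t^{-1}\subset\Ga$ for all $t\in T_J$.
\end{lemma}

\begin{proof}
Let $t$ be one of the three generators in (T2).
The set $J\cup t^{-1}(J)$ has measure at most $3/4$ and so lies in a dyadic arc.
Choose $c\in T$ mapping this arc onto $J$.
Both $c$ and $ct^{-1}$ are in $T_J$, which proves the first assertion.

Let $t\in T_J$.
The group $tF[01]t^{-1}$ is supported in $J$, so it is contained in $F[01]$.
The support of $y[01]$ is a compact subset of the interior of $J$.
By (T1), applied inside $J$, the map $t$ agrees on this support with some $f\in F[01]$.
Hence $t\,y[01]\,t^{-1}=f\,y[01]\,f^{-1}\in\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
Take $\xi_n$ and $\varep_n$ from Lemma \ref{lem:almostT}, with $n$ large.
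Let $\zeta_n$ be the nearest point to $\xi_n$ in $Z_{\varep_n}$ and put $r_n=\|\zeta_n-\xi_n\|$.
By \eqref{eq:log},
$$r_n\leq\|\xi_n-o\|+\rho_o(\varep_n)\leq C\log n.$$
Consider the subgroup
$$G_0=\{g\in G:\ \|g\zeta_n-\zeta_n\|\to0\}.$$
It contains $\Ga$, since $D(\zeta_n)\leq\varep_n$.

{\bf Claim:} The subgroup $G_0$ contains $T_J$.

Fix $t\in T_J$; constants may now depend on $t$.
By Lemma \ref{lem:compress} there is $m\geq 0$ such that the elements of $t\Sigma[01]t^{-1}$ have length at most $2^m$ in $\Ga$.
Thus $D(t^{-1}\eta)\leq2^mD(\eta)$ for all $\eta\in\cB$.
Let $\eta_n$ be the nearest point to $\xi_n$ in $Z_{2^{-m}\varep_n}$.
Then both $\eta_n$ and $t^{-1}\eta_n$ belong to $Z_{\varep_n}$.

Each fixed element of $T$ moves $\xi_n$ by at most a constant times $\varep_n$.
Using this for $\Theta$ and for $t$, and applying \eqref{eq:rho} $m$ times, we obtain
$$\|\eta_n-\xi_n\|\leq r_n+C\varep_n\quad\text{and}\quad\|t^{-1}\eta_n-\xi_n\|\leq r_n+C\varep_n.$$
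Let $\eta$ be either $\eta_n$ or $t^{-1}\eta_n$.
By \eqref{eq:UC}, applied to the convex set $Z_{\varep_n}-\xi_n$,
$$\|\eta-\zeta_n\|^p\leq2^{p-1}\big((r_n+C\varep_n)^p-r_n^p\big)\leq C\varep_n(\log n)^{p-1},$$
and this tends to $0$.
Therefore
$$\|t\zeta_n-\zeta_n\|\leq\|\zeta_n-t^{-1}\eta_n\|+\|\eta_n-\zeta_n\|\to0,$$
which proves the claim.

By Lemma \ref{lem:compress} the group $G_0$ contains $T$.
It also contains $y[01]$, and hence $y$.
So $G_0=G$.
The action was arbitrary, and Lemma \ref{lem:compact}(2) finishes the proof.
\end{proof}

\section{Construction of Kazhdan groups of diffeomorphisms}\label{sec:construction}

In this section we find a diffeomorphism $y$ to which Theorem \ref{theo:criterion} applies.
Fix $0<\al<1/p$ and choose $\lambda>2$ with
\begin{equation}\label{eq:lambda}
\lambda^\al<2^{1/p}.
\end{equation}
We work in the coordinate given by Proposition \ref{prop:GS} and keep the notation $\psi_w$, $I_w$, $g[w]$, $\Delta_k$, $F$, $T$ for the conjugated objects.
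Theorem \ref{theo:criterion} is not affected by this change of coordinate.

\subsection{Clones of vector fields}

Let $\cV$ be the Banach space of $C^1$ functions $X:\R\to\R$ vanishing outside $[0,1]$ such that
$$\|X\|:=\sup_{x\neq z}\frac{|X'(x)-X'(z)|}{|x-z|^\al}<\infty.$$
Both $|X|$ and $|X'|$ are bounded by $\|X\|$.
We regard $X$ as a vector field and write $\exp(X)$ for its time-one map.
This is a $C^{1+\al}$ diffeomorphism supported in $[0,1]$, as one sees from the formula
$$\log\exp(X)'(x)=\int_0^1X'\big(\exp(\sigma X)(x)\big)\,d\sigma.$$
Define $X[w]=(\psi_w'X)\circ\psi_w^{-1}$ on $I_w$ and $X[w]=0$ elsewhere, and put $\Delta_kX=\sum_{|w|=k}X[w]$.
Then $\exp(X[w])=\exp(X)[w]$ and $\exp(\Delta_kX)=\Delta_k(\exp X)$.

\begin{lemma}\label{lem:holder}
There is a constant $C_2$ such that, for all $k\geq1$ and all words $w$ of length $k$, the maps $X\mapsto X[w]$ and $X\mapsto\Delta_kX$ are linear operators on $\cV$ of norm at most $C_2k^2\lambda^{k\al}$.
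\end{lemma}

\begin{proof}
Put $\nu_w=\psi_w''/\psi_w'$, and let $c\geq1$ bound $|\nu_i|$ and $|\nu_i'|$ for $i=0,1$.
For a letter $i$ and a word $v$ the chain rule gives
\begin{align*}
\nu_{iv}&=(\nu_i\circ\psi_v)\,\psi_v'+\nu_v,\\
\nu_{iv}'&=(\nu_i'\circ\psi_v)\,(\psi_v')^2+(\nu_i\circ\psi_v)\,\psi_v'\,\nu_v+\nu_v'.
\end{align*}
Since $0<\psi_v'\leq1$, we obtain by induction that $|\nu_w|\leq ck$ and $|\nu_w'|\leq c^2k^2$.

On $I_w$ we have
$$X[w]'=(X'+\nu_wX)\circ\psi_w^{-1}.$$
The function $X'+\nu_wX$ has $\al$-H\"older constant at most $3c^2k^2\|X\|$ on $[0,1]$, and $\psi_w^{-1}$ is $\lambda^k$-Lipschitz.
Hence $X[w]'$ has $\al$-H\"older constant at most $3c^2k^2\lambda^{k\al}\|X\|$ on $I_w$.
Both $X[w]$ and $X[w]'$ vanish at the endpoints of $I_w$.
Extending by zero, or summing over intervals with disjoint interiors, therefore gives an element of $\cV$ and at most doubles the H\"older constant.
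\end{proof}

\subsection{A vector field containing its own clones}

{\bf Fixed data.}
Let $U$ be a finite subset of $\Diff_c^\infty$ containing $x_0[01]$ and $x_1[01]$.
By Section \ref{sec:smooth} there are smooth vector fields $X_1,\dots,X_m$ with compact support in $(0,1)$ such that $U$ lies in the derived group of $\langle\exp X_1,\dots,\exp X_m\rangle$.
Choose a separated tuple
$$(a_0,c_0,b_0,\ a_1,c_1,b_1,\ \dots,\ a_m,c_m,b_m).$$
For $0\leq j\leq m$ choose $t_j\in F$ with $t_j\psi_{a_j}=\psi_{c_j}$ which is the identity on all the $I_{b_i}$ and on all the $I_{a_i}$ with $i\neq j$.
It exists because replacing $a_j$ by $c_j$ in $(a_0,b_0,\dots,a_m,b_m)$ gives another separated tuple.
None of these choices depends on the integer $k$ below.

{\bf The equation.}
Given integers $k,L\geq1$ we consider the following equation for $Y\in\cV$:
\begin{equation}\label{eq:Y}
Y=\frac1L\sum_{j=0}^m\Big((\Delta_kX_j)[a_j]-(\Delta_kX_j)[b_j]\Big),\quad\text{where }X_0:=Y[01].
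\end{equation}
The right-hand side is an affine function of $Y$.
By Lemma \ref{lem:holder}, its linear part has norm at most $C_3k^2\lambda^{k\al}/L$, with $C_3$ independent of $k$.
We take
\begin{equation}\label{eq:L}
L=\lceil2C_3k^2\lambda^{k\al}\rceil.
\end{equation}
The contraction principle then provides a unique solution $Y\in\cV$.
Put $y=\exp(Y)$.
Since $Y$ is supported in the union of the $I_{a_j}$ and $I_{b_j}$, the map $y$ is compactly supported and belongs to $\Diff_+^{1+\al}(S^1)$.
We define $\Sigma$, $\La$ and $G$ from $y$ as in Section \ref{sec:criterion}.

\begin{proposition}\label{prop:words}
The following assertions hold.
\begin{enumerate}
\item The element $y$ is a product of conjugates under $F$ of the commutators $[y,t_j]$.
\item For each $g\in U\cup\{y[01]\}$, the element $(\Delta_kg)[a_0]$ belongs to $\La$.
Its word length is at most $C_4L$, with $C_4$ independent of $k$.
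\end{enumerate}
\end{proposition}

\begin{proof}
Proof of (1).
Put $\phi_j=\exp(X_j)$ and $h_j=\exp(L^{-1}\Delta_kX_j)$ for $0\leq j\leq m$.
Then $\phi_0=y[01]$ and $h_j^L=\Delta_k\phi_j$.
The terms of \eqref{eq:Y} have disjoint supports, so
\begin{equation}\label{eq:y}
y=\prod_{j=0}^mh_j[a_j]\,h_j^{-1}[b_j].
\end{equation}
Conjugation by $t_j$ replaces the factor $h_j[a_j]$ by $h_j[c_j]$ and fixes all the other factors.
Therefore
$$[y,t_j]=h_j[a_j]\,h_j^{-1}[c_j].$$
If $(u,v)$ is any separated pair, we deduce that
\begin{equation}\label{eq:pair}
h_j[u]\,h_j^{-1}[v]=f\,[y,t_j]\,f^{-1},
\end{equation}
where $f\in F$ depends only on $j,u,v$ and not on $k$.
Taking $(u,v)=(a_j,b_j)$ and using \eqref{eq:y} we get
\begin{equation}\label{eq:perfect}
y=\prod_{j=0}^mf_j\,[y,t_j]\,f_j^{-1},
\end{equation}
with $f_j\in F$ independent of $k$.

Proof of (2).
Let $\bF$ be the free group on $e_0,\dots,e_m$, and let $\omega\mapsto\omega(\phi)$ be the morphism sending $e_j$ to $\phi_j$.

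{\bf Claim:} Each $g\in U\cup\{y[01]\}$ is equal to $\omega(\phi)$ for some $\omega\in[\bF,\bF]$ that does not depend on $k$.

For $g\in U$ this is the choice of $X_1,\dots,X_m$.
In particular, every element of $F[01]$ is a word in $\phi_1,\dots,\phi_m$ that does not depend on $k$.
For $g=y[01]$, apply the morphism $h\mapsto h[01]$ to \eqref{eq:perfect}.
On the right-hand side write $\phi_0$ for $y[01]$, and use such words for $f_j[01]$ and $t_j[01]$.
This proves the claim.

Define two morphisms $\kappa,\kappa':\bF\to\La$ by
$$\kappa(e_j)=\big(h_j[a_0]\,h_j^{-1}[c_0]\big)^L\quad\text{and}\quad\kappa'(e_j)=\big(h_j[a_0]\,h_j^{-1}[b_0]\big)^L.$$
By \eqref{eq:pair} these elements lie in $\La$, and their lengths are at most $L$ times a constant independent of $k$.
On $I_{a_0}$, both $\kappa(\omega)$ and $\kappa'(\omega)$ coincide with $(\Delta_k\omega(\phi))[a_0]$.
Outside $I_{a_0}$ they are supported in the disjoint intervals $I_{c_0}$ and $I_{b_0}$ respectively.
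Hence
$$[\kappa(\omega),\kappa'(\omega')]=\big(\Delta_k[\omega(\phi),\omega'(\phi)]\big)[a_0]\quad\text{for all }\omega,\omega'\in\bF.$$
Write each of the finitely many words given by the claim as a product of commutators in $\bF$.
The last formula then proves (2).
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{theo:main}
Let $H$ be a finitely generated subgroup of $\Diff_+^\infty(S^1)$.
For a suitable set $U$ and all large $k$, the subgroup $G=\langle T,y\rangle$ of $\Diff_+^{1+\al}(S^1)$ is simple, contains $H$, and has a fixed point in each of its actions on a Clarkson space.
\end{theorem}

\begin{proof}
We choose $U$ first, and then check the three properties.

Each generator of $H$ is a product of smooth diffeomorphisms supported in proper arcs.
Each of these is conjugate under $T$ to an element of $\Diff_c^\infty$.
Hence there is a finite set $B\subset\Diff_c^\infty$ with $H\subset\langle T,B\rangle$.
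Since $\Diff_c^\infty$ is simple, each $\gamma\in B$ is a product of elements $gfg^{-1}$ with $f\in F[01]$ and $g\in\Diff_c^\infty$.
Let $U$ consist of $x_0[01]$, $x_1[01]$ and the finitely many conjugators $g$ that occur.

{\bf Fixed points.}
By Proposition \ref{prop:words}(1) we have $y\in[\La,\La]$.
Consider the antichain $W=\{a_0w:\ |w|=k\}$, which has $2^k$ elements.
For $s\in\Sigma$ the element $d_s$ of Definition \ref{def:short} is $(\Delta_k(s[01]))[a_0]$.
By Proposition \ref{prop:words}(2) its length is at most $C_4L$.
By \eqref{eq:lambda} and \eqref{eq:L} we have $C_4L\leq2^{k/p}/8$ for all large $k$.
For such $k$ the group $\La$ has short diagonals, and Theorem \ref{theo:criterion} applies.

{\bf The group contains $H$.}
Fix $w\in W$.
For $g\in U$ the element $(\Delta_kg)[a_0]$ of $G$ acts on $I_w$ as $g[w]$.
It therefore conjugates $f[w]\in F$ to $(gfg^{-1})[w]$, for every $f\in F[01]$.
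Consequently $\gamma[w]\in G$ for all $\gamma\in B$.
Since $\gamma$ is conjugate to $\gamma[w]$ under $F$, we get $B\subset G$ and so $H\subset G$.

{\bf Simplicity.}
Let $K$ be a normal subgroup of $G$ with a nontrivial element $g$.
Choose an sdi $I_v$ disjoint from its image under $g$.
For $f,f'\in F[v]$ we have $[f,f']=[[f,g],f']\in K$.
As $F$ is not abelian and $T$ is simple, $K$ contains $T$.
By Proposition \ref{prop:words}(1) it also contains $y$, and thus $K=G$.
\end{proof}

This proves Theorem \ref{theol:B}, because a countable group has property (T) exactly when all its affine isometric actions on real Hilbert spaces have a fixed point \cite[Theorem 2.12.4]{BHV08}.

\begin{proof}[Proof of Theorem \ref{theol:A}]
If $r<3/2$, apply Theorem \ref{theol:B} with $p=2$ and $r-1<\al<1/2$.
If $r\geq3/2$, every Kazhdan subgroup of $\Diff_+^r(S^1)$ is finite by the theorem of Navas \cite{Nav02,Nav11}.
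\end{proof}

\begin{corollary}\label{cor:line}
For every $1\leq r<3/2$ there is an infinite Kazhdan group of orientation-preserving $C^r$ diffeomorphisms of $\R$.
\end{corollary}

\begin{proof}
Take $p=2$ and $r-1<\al<1/2$, and let $H\subset\mathrm{PSL}_2(\R)$ be the fundamental group of a closed hyperbolic surface.
Let $\widetilde G$ be the group of all lifts to $\R$ of elements of $G$.
It is a central extension of $G$ by the group $\Z$ of integer translations.
The action of $H$ has nonzero Euler number, so a nonzero integer translation is a product of commutators in $\widetilde G$.
As $G$ is perfect, $\widetilde G$ has finite abelianisation.
A central extension of a Kazhdan group with finite abelianisation is a Kazhdan group, by a theorem of Serre \cite[Theorem 1.7.11]{BHV08}.
\end{proof}

\end{document}
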